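# A Milnor–Thurston theorem for surface diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every $C^\infty$ surface diffeomorphism with positive entropy has a monotone factor with constant expansion and the same entropy. After separating finitely many nodes and passing to the return map of a component, the factor is a measurable pseudo-Anosov homeomorphism of a closed surface. If there is a single homoclinic class of positive entropy, the factor is de Carvalho's 0-entropy quotient. This proves a conjecture of Boyland, de Carvalho and Hall for $C^\infty$ maps. The surface also carries a two-dimensional geodesic metric in which the entropy is the logarithm of the Lipschitz constant.

## 1. Introduction

A piecewise monotone interval map with entropy $\log\lambda>0$ is monotonically semiconjugate to a map of constant slope $\pm\lambda$ [MT]. De Carvalho [dC] proposed a counterpart for a surface homeomorphism $f$. Two points are *0-entropy equivalent* if they lie in a continuum $C$ whose Bowen entropies $h_f(C)$ and $h_{f^{-1}}(C)$ both vanish. The quotient should be a pseudo-Anosov map in a generalized sense.

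The previous results are as follows.

- De Carvalho [dC] constructed generalized pseudo-Anosov models for Markov thick graph maps. Bonatti–Jeandenans [BJ] and Mello (see [BCH1, §1]) obtained such quotients for uniformly hyperbolic Smale diffeomorphisms. Handel [Ha] obtained a pseudo-Anosov factor for maps of minimal entropy in a pseudo-Anosov isotopy class.
- De Carvalho and Paternain [dCP] showed that the 0-entropy quotient of any $C^{1+\alpha}$ diffeomorphism is a generalized cactoid on which every nontrivial continuum carries entropy.
- García-Sassi and Tal [GT] constructed mixing monotone factors in relative pseudo-Anosov isotopy classes. Crovisier, García-Sassi, Lima and Tal [CGLT] proved that transitive monotone factors of $C^\infty$ diffeomorphisms have a unique measure of maximal entropy when their entropy is positive. These results, like [dCP], do not give constant expansion.
- Boyland, de Carvalho and Hall [BCH1, BCH2] introduced measurable pseudo-Anosov maps and built a family of them from tent maps. They conjectured that *the 0-entropy quotient of any surface diffeomorphism with a single homoclinic class is a measurable pseudo-Anosov map* [BCH1, §1].

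### Measurable pseudo-Anosov maps

We recall the definition from [BCH2, §2]. Let $\Sigma$ be a closed surface with a non-atomic probability measure of full support.

A *measured turbulation* is a partition of a Borel set of full measure into continuous injective images of $\mathbb R$, called *streamlines*. Each streamline has a non-atomic *stream measure* of full support, finite on compact arcs. The turbulation is *tame* if stream arcs of small measure have uniformly small diameter. Two turbulations are *transverse* if they cross topologically at almost every point.

A *tartan* consists of two Borel families of disjoint stream arcs, one from each turbulation. The arcs have bounded measure and lie in one open disc. Each arc of one family meets each arc of the other exactly once, transversally or at an endpoint, in a consistent order. The tartan is *compatible* if its product coordinates are bimeasurable and identify the ambient measure on its intersection set with the product of the stream measures. The pair of turbulations is *full* if countably many such intersection sets cover almost everything, and every nonempty open set contains a compatible tartan of positive measure.

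A measure-preserving homeomorphism is *measurable pseudo-Anosov with dilatation $\lambda>1$* if it preserves a transverse, tame, full pair of turbulations with all streamlines dense, and multiplies the measures of their arcs by $\lambda$ and $\lambda^{-1}$ respectively.

### Results

Throughout, $f$ is a $C^\infty$ diffeomorphism of a closed connected surface $M$. Let $H$ be a homoclinic class with $h_{\rm top}(f|_H)=\log\lambda>0$, period $\ell$, and measure of maximal entropy $\mu$. If $h_{\rm top}(f)>0$, some class has $\log\lambda=h_{\rm top}(f)$ [BCS1].

**Theorem A.** There is a semiconjugacy $\pi=\pi_H:M\to X$ with connected fibres, from $f$ onto a homeomorphism of $X$, with these properties.

1. $X$ is obtained from a closed surface $\Sigma$ with $\ell$ components by identifying finitely many points. The homeomorphism lifts to $F:\Sigma\to\Sigma$, which permutes the components cyclically. If $M=S^2$ and $\ell=1$, then $X=\Sigma=S^2$.
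2. On each component, $F^\ell$ is measurable pseudo-Anosov with dilatation $\lambda^\ell$, for the normalized restriction of $\pi_*\mu$.
3. $h_{\rm top}(F)=\log\lambda$, and $\pi_*\mu$ is the unique measure of maximal entropy. The map $\pi$ is an isomorphism for every ergodic measure on $H$ with positive entropy.

**Theorem B.** A continuum $C\subset M$ has $h_f(C)=h_{f^{-1}}(C)=0$ if and only if $\pi_H(C)$ is a point for every class $H$ of positive entropy. In particular, if there is only one such class, then $\pi_H$ is the 0-entropy quotient.

Theorems A and B prove the conjecture for $C^\infty$ maps. They apply, for example, to every transitive $f$ with positive entropy [BCS1, Theorem 1]. The identifications in A(1) must be allowed: $X$ is connected even when $\ell>1$.

A measurable pseudo-Anosov structure is defined only almost everywhere. Our last theorem gives a bound valid at every point.

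**Theorem C.** Each component of $\Sigma$ has a geodesic metric $d$ that induces its topology and has Hausdorff and box dimension 2. The length of every stream arc equals its stream measure, and
$$\lambda^{-1}d(x,y)\le d(Fx,Fy)\le\lambda\, d(x,y).$$
Thus $h_{\rm top}(F)=\log\operatorname{Lip}(F)=\log\operatorname{Lip}(F^{-1})$.

We make no claim in finite smoothness, where $\mu$ need not exist [Bu]. We also do not construct a complex structure on $\Sigma$.

### Method

The main step is to show that $\mu$ is the product of two transverse measures on the set of *all* transverse intersections of typical global leaves. This rests on a Kraft inequality for hyperbolic branches. We then collapse the continua that neither transverse measure sees.

Hyperbolic branches come from Katok [Ka] and Climenhaga–Luzzatto–Pesin; we write them in the implicit form used by Shilnikov and Palis–Yoccoz. Our transverse measures follow Ruelle–Sullivan and Connes, and their intersection is modelled on [BLS]. Margulis measures obtained from Markov codings appear in [BD]. Lemma 4.2 adapts the dynamical Sard lemma of [BCS1]. Statement A(3) is of the kind proved in [CGLT].

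## 2. Tools

An ergodic measure $m$ of positive entropy has exponents $\chi^u>0>-\chi^s$. Almost every $x$ has stable and unstable *leaves* $W^s(x),W^u(x)$, which are injectively immersed $C^\infty$ lines. A single leaf is $m$-null, since otherwise contracting one of its arcs would produce an atom. We use four known facts.

**(T1) Homoclinic classes** [BCS1, Theorems 1–2 and §2]. Two such measures are *related* if the unstable leaves of a positive-measure set for each one cross transversally the stable leaves of a positive-measure set for the other. Every such measure is carried by a homoclinic class. Those carried by $H$ are exactly those related to $\mu$. The measure $\mu$ is the unique measure of maximal entropy on $H$, and it is isomorphic to a Bernoulli shift times a cyclic permutation of order $\ell$.

**(T2) Unstable partitions** [LS, LY]. There is a measurable partition $\eta$, refined by $f^{-1}\eta$, with conditional entropy $H_m(f^{-1}\eta\mid\eta)=h(m)$. Almost every atom $\eta(x)$ lies in $W^u(x)$ and contains a neighbourhood of $x$ there. The atoms $(f^n\eta)(x)$ eventually contain any compact arc of $W^u(x)$. The conditional measures have dimension $h(m)/\chi^u>0$. The sets saturated by unstable leaves form the Pinsker algebra, modulo null sets. The same holds with time reversed.

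**(T3) Lyapunov charts** [Ka, LY]. For small $\epsilon>0$ there are charts $\Phi_x$, each a linear map followed by $\exp_x$, on squares of radius $r(x)$, where $|\log r(fx)-\log r(x)|\le\epsilon$. In the charts, $Df$ is $\epsilon$-close to a diagonal matrix with entries of modulus $e^{\chi^u},e^{-\chi^s}$. The Lipschitz constants of $Df^{\pm1}$ and of $\Phi_x^{\pm1}$ are $O(1/r(x))$.

**(T4) Fibre entropy** [DS]. Suppose that a factor map between compact systems of finite entropy preserves the entropy of every ergodic measure. Then every fibre has zero Bowen entropy. This is a case of the conditional variational principle.

### Boxes and branches

A *box* is a square $Q=[-1,1]^2$ in smooth local coordinates $(u,v)$, with the maximum norm. A *u-graph* is a $C^1$ graph $v=g(u)$ over $[-1,1]$ with $|g|,|g'|\le1/4$. Define *s-graphs* symmetrically. Each u-graph crosses each s-graph exactly once, transversally. Distinct u-graphs that are arcs of unstable leaves are disjoint.

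An *$n$-branch*, for $n\ge1$, is a $\frac12$-Lipschitz map $\beta=(a,b):Q\to Q$ such that
$$f^n(a(u,v),v)=(u,b(u,v)).$$
Write $n(\beta)=n$. Its *domain* is $D_\beta=\{(a(u,v),v):(u,v)\in Q\}$. Its *trace* on a u-graph $I$ is $I\cap D_\beta$. Solving $v=g(a(u,v))$ by contraction shows that the trace is a compact arc, mapped by $f^n$ onto a graph over $[-1,1]$.

Branches compose. Given $\beta$ and $\beta'=(a',b')$, the equations $u_1=a'(u,v_1)$, $v_1=b(u_1,v)$ have a unique solution, which is $\frac12$-Lipschitz in $(u,v)$. Then $(a(u_1,v),b'(u,v_1))$ is a branch of time $n(\beta)+n(\beta')$, with domain $D_\beta\cap f^{-n(\beta)}D_{\beta'}$.

**Lemma 2.1.** Let $m$ be ergodic with positive entropy, and let $m(P)>0$. There are arbitrarily small boxes $Q$ and compact sets $\Gamma\subset P\cap Q$ of positive measure for which the following statements, and their time reversals, hold.

(a) Each $x\in\Gamma$ lies on a u-graph $I^u(x)\subset W^u(x)$ with $|g|,|g'|\le1/8$. These *plaques* depend continuously on $x$ in the $C^1$ topology, and shrink uniformly under backward iteration.

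(b) Let $x$ be typical, and let a $C^1$ curve $\gamma$ cross $W^s(x)$ transversally at $z$. For large $n$ with $f^nx\in\Gamma$, we have $f^nz\in I^s(f^nx)$, and $f^n\gamma$ contains a u-graph through $f^nz$. Its $C^1$ distance to $I^u(f^nx)$ tends to zero.

(c) There is $n_0$ such that, if $x,f^nx\in\Gamma$ and $n\ge n_0$, then $x$ lies in the domain of an $n$-branch.

(d) Let $x$ be typical, and let $I\subset W^u(x)$ be any u-graph. For large $n$ with $f^{-n}x\in\Gamma$, the arc $f^{-n}I$ is the trace of an $n$-branch on $I^u(f^{-n}x)$.

*Proof.* By Lusin's theorem, assume that $P$ is compact, that $r\ge r_0$ on it, and that the charts and local leaves vary continuously on it. Choose $x_0\in\operatorname{supp}(m|_P)$. Let $Q=\Phi_{x_0}([-\rho,\rho]^2)$, rescaled, with $\rho\ll r_0$. Let $\Gamma$ be a neighbourhood of $x_0$ in $P$ so small that the rescaled changes of chart between its points are very $C^1$-close to the identity. Then (a) and (b) are the stable manifold theorem and the inclination lemma in Lyapunov charts.

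Apply the graph transform to horizontal lines. The orbit segments staying in the charts at $x,\dots,f^nx$ are then described by
$$f^n(a_n(u,v),v)=(u,b_n(u,v)).$$
Here $a_n,b_n$ vanish at the origin, and for some $\kappa<1$ the usual cone estimates give
$$|\partial_ua_n|,\ |\partial_vb_n|\le\kappa^n,\qquad |\partial_va_n|,\ |\partial_ub_n|\le1/100.$$
For large $n$, the near-identity changes of chart at both ends leave the Lipschitz constant below $1/2$. This proves (c).

For (d), fix $j$ such that $f^{-j}$ maps a slight extension of $I$ into the local unstable leaf of $y=f^{-j}x$. Use the description above from $f^{-n}x$ to $y$. As $n\to\infty$, the function $b_{n-j}(u,v)$ converges in $C^1$ to the function of $u$ whose graph is that local leaf.

Let $(U,V)$ be the $Q$-coordinates of $f^j\Phi_y(u,b_{n-j}(u,v))$. They converge in $C^1$ to a regular parametrization of the extension of $I$, independent of $v$. So we can solve for $u$ as a function of $(U,v)$, with $\partial_Uu$ bounded and $\partial_vu\to0$. In these variables, $V$ converges in $C^1$ to the function defining $I$, while $\partial_Ua_{n-j}\to0$ and $|\partial_va_{n-j}|\le1/100+o(1)$. Changing the initial chart gives the required branch. ∎

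## 3. Leaf measures with constant expansion

Let $\eta$ be the partition (T2) for $\mu$. Apply Lemma 2.1 to $\mu$, choosing $P$ and $Q$ so that $I^u(x)\subset\eta(x)$ for $x\in\Gamma$, and likewise for the stable partition.

**Lemma 3.1.** There are at most $\lambda^n$ branches of time $n$. If $\beta_1,\dots,\beta_k$ have disjoint traces on one u-graph, then
$$\sum_i\lambda^{-n(\beta_i)}\le1.$$

*Proof.* If two $n$-branches have intersecting domains, they agree at some $(u,v)$. On the domain, the first component of $f^n$ has $u$-derivative of modulus at least 2. By the implicit function theorem, the set where the branches agree is open as well as closed. Hence distinct $n$-branches have disjoint domains.

Take $N\ge2$ of them. For every bi-infinite sequence of these branches, the equations
$$u_i=a_i(u_{i+1},v_i),\qquad v_{i+1}=b_i(u_{i+1},v_i)$$
have a unique solution, by contraction. We obtain a hyperbolic horseshoe for $f^n$, conjugate to the full $N$-shift. Its local leaves are $\frac12$-Lipschitz graphs across $Q$, so they cross the plaques of $\Gamma$ transversally. This gives an ergodic measure of entropy $(\log N)/n$ related to $\mu$. By (T1), $N\le\lambda^n$.

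Next, distinct words in the $\beta_i$ with the same total time give distinct branches. Indeed, the trace of the composite determines its first letter. After that letter is removed, the two remaining composites have equal times and intersecting domains. So they are equal, and we conclude by induction.

Grouping the words of $j$ letters by total time now gives
$$\Big(\sum_i\lambda^{-n(\beta_i)}\Big)^j\le j\max_i n(\beta_i).$$
Let $j\to\infty$. ∎

**Proposition 3.2.** Almost every unstable leaf $L$ carries a non-atomic measure $\nu_L$, depending measurably on $L$, which is finite on compact arcs and infinite on half-leaves. Its normalized restrictions to the atoms of $f^n\eta$ are the conditional measures of $\mu$, and
$$\nu_{fL}(fA)=\lambda\,\nu_L(A).\tag{3.1}$$

*Proof.* Let $\mu_x$ be the conditional measure on $\eta(x)$, and put
$$\varphi(x)=-\log\mu_x\big((f^{-1}\eta)(x)\big)-\log\lambda .$$
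Then $\int\varphi\,d\mu=0$, and the Birkhoff sums satisfy
$$e^{-S_n\varphi(x)}=\lambda^n\mu_x\big((f^{-n}\eta)(x)\big).$$

Fix a plaque $I=I^u(x)$. Call the trace $T$ of $\beta$ on $I$ *$t$-light* if $\lambda^{n(\beta)}\mu_x(T)<t$. Any finite family of intervals has a subfamily with the same union that splits into two families of disjoint intervals. By Lemma 3.1, the union of the $t$-light traces therefore has $\mu_x$-measure at most $2t$. So for $\mu_x$-almost every $y\in I$ there is $t>0$ such that $y$ lies in no $t$-light trace.

Suppose also that $y,f^ny\in\Gamma$ and $n\ge n_0$. By Lemma 2.1(c), $y$ lies in a trace $T$ with $f^nT=I^u(f^ny)\subset\eta(f^ny)$. Hence $e^{-S_n\varphi(y)}\ge t$. An atom contains only countably many plaques, so
$$w(x)=\sup\{S_n\varphi(x):n\ge0,\ f^nx\in\Gamma\}$$
is finite almost everywhere on $\Gamma$, and hence almost everywhere.

Clearly $w-w\circ f\ge\varphi$. If the inequality were strict on a set of positive measure, the ergodic theorem would give $(w-w\circ f^n)/n$ a positive limit. But this quantity tends to zero in measure. Thus
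$$\varphi=w-w\circ f.\tag{3.2}$$

For $k\ge1$, the function $\varphi\circ f^{-k}$ is constant on atoms of $\eta$. For typical $x,y$ in one atom, it follows that
$$w(x)-w(y)=w(f^{-n}x)-w(f^{-n}y).$$
The two backward orbits are asymptotic. They return simultaneously, infinitely often, to a compact set of measure greater than $1/2$ on which $w$ is continuous. So $w(x)=w(y)$.

Give $\eta(x)$ the measure $e^{w(x)}\mu_x$. By (3.2), the measures $\lambda^nf^n_*\big(e^{w(f^{-n}x)}\mu_{f^{-n}x}\big)$ on $(f^n\eta)(x)$ extend one another. Their limit is $\nu_L$, and it satisfies (3.1).

Finally, consider the mass of $\{x\}$, and the smaller of the masses of the two half-leaves at $x$. Both are multiplied by $\lambda$ under $f$, so by recurrence each is almost surely $0$ or $\infty$. The first is finite, hence zero. The second is then almost surely positive, hence infinite. ∎

Applying this to $f^{-1}$ gives measures on stable leaves, also written $\nu$, which scale by $\lambda^{-1}$. Shrink $\Gamma$ so that the $\nu$-measures of all its plaques are bounded below by a positive constant.

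## 4. Global product structure

Fix an invariant $\sigma$-compact set $Y$ of full measure. Take its points typical for all the preceding statements, and generic in both time directions for continuous functions and for $1_\Gamma$. Call their leaves *regular*. We will discard further null sets of leaves by shrinking $Y$.

Let $\mathcal W^u,\mathcal W^s$ be the unions of the regular leaves, and $\mathcal W=\mathcal W^u\cup\mathcal W^s$. Every compact arc of a regular leaf lies in the interior of an iterate of a plaque. Thus these sets and their leaf relations are $\sigma$-compact. The countable sums below are measurable by the Lusin–Novikov theorem.

### Transverse measures

Write $\nu_x=\nu_{W^u(x)}$. For Borel $G\ge0$,
$$\iint G(x,y)\,d\nu_x(y)\,d\mu(x)=\iint G(y,x)\,d\nu_x(y)\,d\mu(x).\tag{4.1}$$
This holds with $y$ restricted to $(f^n\eta)(x)$ by disintegration, and in general by monotone convergence.

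Choose a Borel kernel $k(z,x)\ge0$ on pairs in the same regular unstable leaf $L$, with $\int k(z,x)\,d\nu_L(x)=1$. For example, use the normalized indicator of a large leaf interval about $z$. For a measurable family $\sigma=(\sigma_L)$ of measures on leaves, define
$$[\sigma](A)=\int\!\!\int_A k(z,x)\,d\sigma_{W^u(x)}(z)\,d\mu(x).$$
All families we use are countable sums of finite kernels, so Tonelli's theorem applies. The definition is independent of $k$: insert $1=\int k'(z,y)\,d\nu_x(y)$ and apply (4.1). Equations (4.1) and (3.1) also give
$$[\nu]=\mu,\qquad [f_*\sigma]=\lambda^{-1}f_*[\sigma].\tag{4.2}$$

A *transversal* is a Borel set $T\subset\mathcal W^u$ meeting every leaf in a countable set. Let $\tau^u(T)=[\sigma](T)$, where $\sigma$ is counting measure on $T$. Then:

- $\tau^u$ is invariant under leaf-preserving Borel bijections, as one sees by transporting $k$;
- $\tau^u(T)=0$ exactly when almost no leaf meets $T$;
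- $\tau^u(fT)=\lambda^{-1}\tau^u(T)$.

An *unstable family* is a Borel family of disjoint arcs of regular unstable leaves. We measure it by marking one point on each arc. For $A$ contained in the union of such a family $\mathcal A$, taking $k(z,\cdot)$ constant along each arc gives
$$[\sigma](A)=\int_{\mathcal A}\sigma(A\cap I)\,d\tau^u(I).\tag{4.3}$$
Define stable families and $\tau^s$ in the same way, so that $\tau^s(fT)=\lambda\tau^s(T)$.

Let $Z$ be the set of all transverse intersections of regular stable and unstable leaves. For an unstable leaf $L$, the set $L\cap Z$ is a transversal to the stable leaves.

**Proposition 4.1.** Multiply the stable leaf measures by a suitable constant, and discard a null set of leaves. Then for every regular unstable leaf $L$ and Borel $A\subset L$,
$$\nu_L(A)=\tau^s(A\cap Z).\tag{4.4}$$
The same holds with $s$ and $u$ exchanged.

*Proof.* Let $\mathcal U$ be the family of *all* u-graphs in regular unstable leaves. Let $\mathcal U_0\subset\mathcal U$ consist of the plaques of points of $\Gamma\cap Y$. Define $\mathcal S,\mathcal S_0$ similarly. By (4.3) with $\sigma=\nu$, we have $0<\tau^u(\mathcal U_0)<\infty$.

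*Step 1: $\mathcal U$ has finite measure.* Let $\mathcal U_n$ consist of those $I\in\mathcal U$ for which $f^{-n}I$ is the trace of an $n$-branch on a member of $\mathcal U_0$. Each branch contributes at most $\lambda^{-n}\tau^u(\mathcal U_0)$. Hence $\tau^u(\mathcal U_n)\le\tau^u(\mathcal U_0)$ by Lemma 3.1.

By Lemma 2.1(d), each $I\in\mathcal U$ belongs to $\mathcal U_n$ for a set of $n$ of lower density at least $\mu(\Gamma)$. Averaging over $n$ and applying Fatou's lemma gives
$$\mu(\Gamma)\,\tau^u(\mathcal U)\le\tau^u(\mathcal U_0)<\infty.$$
Likewise $\tau^s(\mathcal S)<\infty$.

*Step 2: the intersection measure is finite.* Put $\sigma_L=\tau^s|_{L\cap Z}$ and $\tilde\mu=[\sigma]$. By (4.2), $\tilde\mu$ is $f$-invariant. Let $Z_0$ be the set of intersections of $\mathcal U$ with $\mathcal S$. By (4.3),
$$\tilde\mu(Z_0)=\tau^u(\mathcal U)\,\tau^s(\mathcal S)\in(0,\infty).$$
By Lemma 2.1(b), every point of $Z$ visits $Z_0$ with lower frequency at least $\mu(\Gamma)$. Invariance and Fatou's lemma give $\mu(\Gamma)\tilde\mu(Z)\le\tilde\mu(Z_0)$.

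*Step 3: identification.* Every point of $Z$ is forward generic for $\mu$. So the finite invariant measure $\tilde\mu$ is a multiple of $\mu$, by dominated convergence. Rescale the stable measures so that $\tilde\mu=\mu$.

Now $[\sigma]=[\nu]$. By (4.3) and uniqueness of disintegration, $\sigma=\nu$ on almost every member of $\mathcal U_0$. Discarding the leaves through iterates of the exceptional plaques proves (4.4). With $s$ and $u$ exchanged we obtain another multiple of $\mu$. It gives the same mass to $Z_0$, so it is also $\mu$. ∎

Suppose each arc of an unstable family $\mathcal A$ crosses each arc of a stable family $\mathcal B$ exactly once, transversally. By (4.3) and (4.4),
$$\mu=\tau^u\times\tau^s\quad\text{on the intersection set, identified with }\mathcal A\times\mathcal B.\tag{4.5}$$

### Tangencies are negligible

**Lemma 4.2.** For any $C^\infty$ arc $\gamma$, almost every stable leaf is nowhere tangent to $\gamma$. The same holds for unstable leaves.

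*Proof.* We first show that the tangent line field is Lipschitz on the union of the stable plaques. Let $z\in I^s(x)$ and $z'\in I^s(x')$ be at small distance $\Delta$, and work in the charts along the orbit of $x$.

The two orbits stay in these charts up to a time $n$ with $\Delta\asymp e^{-(\chi^u+O(\epsilon))n}$. At time $k\le n$, their distance is at most $C\Delta e^{(\chi^u+O(\epsilon))k}$. The $k$th image of a unit stable vector at $z'$ has norm $e^{-\chi^sk+O(\epsilon k)+O(1)}$. Once in the horizontal cone, it would expand until time $n$. It therefore stays in the vertical cone up to a time $n'=(1-O(\epsilon))n-O(1)$.

Let $\theta_k\le2$ be the absolute difference of the slopes $du/dv$ of the two stable directions at time $k\le n'$. By (T3),
$$\theta_k\le e^{-\chi^u-\chi^s+O(\epsilon)}\theta_{k+1}+C\Delta e^{(\chi^u+O(\epsilon))k}.$$
For $\epsilon$ small, summation gives
$$\theta_0\le2e^{-(\chi^u+\chi^s-O(\epsilon))n'}+C\Delta\sum_k e^{-(\chi^s-O(\epsilon))k}\le C'\Delta .$$
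This is the Lipschitz bound. By Gronwall's inequality, the horizontal distances between two plaques at different heights are uniformly comparable.

Near a tangency with a plaque, write $\gamma$ as a graph $u=g(v)$. Let $T$ be the set of heights $t$ at which it is tangent to a plaque $u=g_t(v)$. Put $\psi_t=g_t-g$. For $s,t\in T$,
$$|\psi_t'(s)|=|g_t'(s)-g_s'(s)|\le C|g_t(s)-g_s(s)|=C|\psi_t(s)|.$$
If $t$ is not isolated in $T$, this prevents $\psi_t$ from having a zero of finite order at $t$. Hence, for every $k$,
$$\|g_s-g_t\|_\infty\le C|\psi_t(s)|\le C_{t,k}|s-t|^k .$$
Split $T$ into countably many pieces according to $C_{t,k}$. The tangent plaques then meet any u-graph in a set of Hausdorff dimension at most $1/k$, for every $k$. By (T2) and (4.4), they form a $\tau^s$-null family.

Finally, every tangency of $\gamma$ with a regular stable leaf is carried by some $f^n$ to a tangency of $f^n\gamma$ with a plaque. ∎

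Together with (4.4), this gives the following, and its time reversal.

> **Crossing inequality.** If finitely many compact arcs of regular leaves together meet every arc of a stable family $\mathcal B$, then their total $\nu$-measure is at least $\tau^s(\mathcal B)$.

Indeed, the stable arcs among them meet only a null subfamily of $\mathcal B$. The unstable ones therefore meet almost every member of $\mathcal B$ transversally.

### Two further properties of regular leaves

Order $\mathcal U_0$ by height. The measure $\tau^u$ on it is finite and non-atomic. So almost every plaque has positive measure in each of its one-sided neighbourhoods. After discarding a null set of leaves, we have:

**(R1)** Every compact arc of a regular leaf is $C^1$-approximated, on each side, by families of positive transverse measure lying at positive distance from it.

By (T1), the Pinsker algebra of $\mu$ has $\ell$ atoms, permuted cyclically. Let $\mu_i$, $i\in\mathbb Z/\ell$, be the restrictions of $\mu$ to them. By (T2), we may assign each regular leaf a *type* $i$. A positive-measure set of stable, or of unstable, leaves of type $i$ contains almost all of them. After a further discard:

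**(R2)** A regular leaf $L$ of type $i$ satisfies $\operatorname{supp}\nu_L\subset\operatorname{supp}\mu_i\subset\overline L$. It meets almost every leaf of the opposite kind of type $i$, and almost no leaf of another type.

For the inclusion in $\overline L$, apply the preceding zero–one law to the leaves meeting each set of a countable base. For the last assertion, $\nu_L$-almost every point lies on an opposite leaf of type $i$; now use (4.4) and Lemma 4.2.

In particular, any two regular leaves of the same type are joined by a finite chain of regular leaves of that type.

## 5. The quotient surface

Call a continuum *null* if it meets almost no stable leaf and almost no unstable leaf. Two points are equivalent if they lie in a null continuum. Let $\pi:M\to X$ be the quotient map. The relation is $f$-invariant and does not depend on $Y$.

For $z$ on a regular leaf $L$, let $J_L(z)$ be the maximal interval of $L$ containing $z$ with $\nu_L$-measure zero. It is a point or a compact arc, by Proposition 3.2. It is null, by (4.4) and Lemma 4.2.

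A *rectangle* is a closed disc bounded by four arcs of regular leaves, alternately stable and unstable, with corners in $Z$.

**Lemma 5.1 (trapping).** Let $N$ be a neighbourhood of $J=J_L(z)$. There are a smaller neighbourhood $N'$ of $J$, two stable families and two unstable families with the following properties. The families have positive measure and the same type as $L$. Any choice of one arc from each family bounds a rectangle $R$ with $N'\subset\operatorname{int}R$ and $R\subset N$.

Consequently, a continuum meeting both $N'$ and $M\setminus N$ meets every arc of one of the four families.

*Proof.* Say $L$ is unstable, and straighten an arc of it containing $J$ in its interior. Every interval adjacent to $J$ has positive measure. Its points in $Z$ are covered by the interiors of arcs of the countably many families $f^{-n}\mathcal S_0$. By (4.4), one of these families covers a set of positive measure.

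Localize near a point of this set in the support of its measure. By continuity of plaques, we obtain a stable family of positive measure, whose arcs are short, $C^1$-close to one another, and transverse to $L$. Do this on both sides of $J$, inside $N$ and at positive distance from $J$.

By (R1), choose unstable families above and below $L$, close enough to cross all these stable arcs. The types agree by (R2), after removing null subfamilies. Take for $N'$ a connected neighbourhood of $J$ that misses all four families.

A continuum missing one arc from each family misses the boundary of a rectangle. This proves the last assertion. ∎

**Lemma 5.2.** The equivalence classes are null continua and form an upper semicontinuous decomposition. The class of a point $z$ on a regular leaf $L$ is $J_L(z)$. The class of $z\in Z$ is $\{z\}$.

*Proof.* Let null continua $C_k$ converge to $C$ in the Hausdorff metric. If $C$ misses $\mathcal W$, it is null. If $C$ contains $z\in L$, then Lemma 5.1 forces $C_k$ eventually into every neighbourhood of $J_L(z)$. Thus $C\subset J_L(z)$, and again $C$ is null.

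The closure of a class is a Hausdorff limit of finite unions of null continua through one point. So each class is a null continuum. Upper semicontinuity and the description of classes on leaves also follow from the first paragraph. The class of $z\in Z$ is an interval in each of two leaves transverse at $z$, so it is a point. ∎

Thus $X$ is compact metrizable, $\pi$ is monotone, and $f$ induces a homeomorphism of $X$. Arcs of regular leaves with endpoints in $Z$ are *saturated*, that is, unions of classes. So are the boundary and the interior of any rectangle.

### Construction of $\Sigma$

We use $\mathbb Z/2$ coefficients. Let $K$ be a nonempty finite union of classes $C$ with $\check H^1(C)\ne0$. These classes are not arcs or points, so they miss $\mathcal W$.

Every component $V$ of $M\setminus K$ meets $\mathcal W$. Otherwise $\overline V$ would be a null continuum meeting $K$, and hence contained in $K$. By (R2), $M\setminus K$ therefore has at most $\ell$ components. Duality and the exact sequence of the pair give
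$$\dim\check H^1(K)=\dim H_1(M,M\setminus K)\le\dim H_1(M)+\ell-1.\tag{5.1}$$
So there are only finitely many such classes. From now on, $K$ denotes their union, which may be empty.

The same exact sequence shows that $M\setminus K$ has finite-dimensional homology. It is therefore a closed surface $M'$, possibly disconnected, minus a finite set $E$.

Every other class $C$ is cellular. To see this, choose arbitrarily small nested connected subsurface neighbourhoods $N''\subset N'\subset N$ of $C$, with both inclusions zero on $H_1$. Then $N'$ has zero intersection form, so it is planar. Each boundary curve of $N''$ is null-homologous in $N'$, so it bounds a disc there. One of these discs contains $N''$.

These classes, together with the points of $E$, form an upper semicontinuous decomposition of $M'$. Indeed, classes approaching a puncture leave every compact subset of $M\setminus K$, and they are connected. By Moore's theorem for surfaces [Da, §25], the quotient $\Sigma$ is homeomorphic to $M'$.

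The natural map $\Sigma\to X$ identifies only points of $E$. The homeomorphism $f$ extends to the punctures and induces $F$. If $M=S^2$ and $\ell=1$, then $K=\varnothing$ by (5.1). We also write $\pi$ for the map $M\setminus K\to\Sigma$.

Since a continuum disjoint from $\mathcal W$ is null, monotonicity gives:
$$\text{every nondegenerate continuum in }\Sigma\text{ meets }\pi(\mathcal W).\tag{5.2}$$

### Streamlines and components

For a regular leaf $L$, the map $\pi|_L$ collapses exactly the intervals of zero measure. Parametrizing by $\nu_L$ makes $\pi(L)$ a continuous injective image of $\mathbb R$, carrying Lebesgue measure. These are our streamlines. By Lemma 5.2, distinct streamlines of the same kind are disjoint.

By (R2), each streamline of type $i$ has closure $\Sigma_i=\operatorname{supp}\pi_*\mu_i$. The sets $\Sigma_i$ are thus nondegenerate continua, and they cover $\Sigma$ by (5.2).

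Let $z$ lie on a regular leaf $L$ of type $i$. Then $\pi(z)\notin\Sigma_j$ for $j\ne i$. Otherwise a leaf of type $j$ would accumulate on $J_L(z)$. By Lemma 5.1, it would meet a positive-measure family of type $i$, contradicting (R2).

By (5.2), the closed set $B=\bigcup_{i\ne j}(\Sigma_i\cap\Sigma_j)$ is therefore totally disconnected. It is nowhere dense and separates no component of $\Sigma$. Its complement is partitioned by the relatively closed sets $\Sigma_i\setminus B$. So each component of $\Sigma$ equals some $\Sigma_i$. No $\Sigma_i$ lies in $B$, so the $\Sigma_i$ are exactly the $\ell$ components. This proves **Theorem A(1)**.

## 6. Proofs of Theorems A and B

### The measurable pseudo-Anosov structure

The set $Z$ has full measure and its classes are points. Hence $\pi_*\mu$ is non-atomic. We have shown that it has full support, and that each streamline is dense in its component. The stream measures scale by $\lambda^{\pm1}$. Three properties remain.

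*Transversality.* Let $z\in Z$, and take a small rectangle $R$ around it from Lemma 5.1. The unstable arc $\alpha$ through $z$ cuts $\operatorname{int}R$ into two saturated open sets. The two halves of a short stable arc through $z$ lie in different ones. The images of these sets are disjoint open sets whose union is $\pi(\operatorname{int}R)\setminus\pi(\alpha)$. So the stable streamline passes from one side of $\pi(\alpha)$ to the other at $\pi(z)$.

*Tameness.* We prove a stronger statement. An *su-path* is a finite concatenation $\gamma$ of compact stream arcs. Let $|\gamma|$ be the sum of their measures. Diameters in $\Sigma$ refer to a fixed Riemannian metric.

**Lemma 6.1.** If su-paths satisfy $|\gamma_k|\to0$, then $\operatorname{diam}\gamma_k\to0$.

*Proof.* Otherwise a subsequence converges to a nondegenerate continuum. By (5.2), it contains a point $\pi(z)$ with $z$ on a regular leaf $L$, and some other point $y$. Choose a compact neighbourhood $N\subset M\setminus K$ of $J_L(z)$ with $y\notin\pi(N)$, and apply Lemma 5.1.

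For large $k$, the continuum $\pi^{-1}(\gamma_k)$ meets both $N'$ and $M\setminus N$. It is a finite union of arcs of regular leaves. By the crossing inequality, $|\gamma_k|$ is at least the smallest of the measures of the four families. This is a contradiction. ∎

*Fullness.* Take compact subfamilies $\mathcal A\subset\mathcal U_0$ and $\mathcal B\subset\mathcal S_0$ of positive measure, whose arcs have bounded $\nu$-measure. Trim each family at the two extreme arcs of the other. The trimmed arcs are saturated, so their images under $\pi f^n$ have the same intersections and order.

The map $\pi f^n$ is a homeomorphism on the compact intersection set. By (4.4) and (4.5), the images form a compatible tartan as soon as they lie in a disc.

Almost every point has an iterate in $\Gamma$. By exhausting $\mathcal U_0,\mathcal S_0$ and subdividing, we can therefore cover almost all of $\Sigma$ by the intersection sets of countably many such tartans, all of diameter less than any prescribed number. Since open sets have positive measure, both fullness conditions follow.

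To normalize the measure on a component, rescale one of the stream measures. This proves **Theorem A(2)**.

### Entropy

Let $m$ be an ergodic measure on $H$ with positive entropy. Take a set $\Gamma'$ for $m$ as in Lemma 2.1, with $\Gamma'=\operatorname{supp}(m|_{\Gamma'})$. Single leaves are $m$-null. Hence both plaques of almost every $x\in\Gamma'$ are limits of other plaques from both sides.

Since $m$ is related to $\mu$, Lemma 2.1(b) shows that every plaque of $\Gamma'$ is a $C^1$ limit of arcs of regular leaves. So $x$ lies inside arbitrarily small rectangles, and its class is $\{x\}$. By ergodicity, $\pi$ is an isomorphism for $m$.

Conversely, take an ergodic measure of positive entropy for $F$. It gives no mass to $E$, and it lifts to an ergodic measure $m$ on $M$. If $\pi$ collapsed $m$-almost every unstable leaf to a point, it would be Pinsker measurable by (T2), and the factor would have zero entropy.

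So $m$-almost every unstable leaf contains a non-null arc. This arc meets at most one regular unstable leaf. It therefore meets a positive-measure set of regular stable leaves, transversally by Lemma 4.2. The same holds with time reversed. Transverse intersections persist for nearby plaques, so $m$ is related to $\mu$. Now (T1) gives **Theorem A(3)**. ∎

### Proof of Theorem B

Suppose $\pi_H(C)$ is not a point. Then $C$ is not null. Say it meets a positive-measure set of stable leaves. For some $k$, the continuum $f^kC$ meets $I^s(x)$ for all $x$ in a set $A\subset\Gamma$ of positive measure. These plaques shrink uniformly, so Katok's entropy formula [Ka] gives
$$h_f(C)=h_f(f^kC)\ge h_f(A)\ge\log\lambda>0 .$$
In the unstable case, $h_{f^{-1}}(C)>0$ in the same way.

Conversely, consider the product of the countably many maps $\pi_H$. By (T1) and Theorem A(3), it preserves the entropy of every ergodic measure. By (T4), its fibres have zero entropy for both $f$ and $f^{-1}$. ∎

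## 7. Proof of Theorem C

The *$k$-diameter* of a set is the largest diameter of its iterates at times $0,\dots,k$. We need two more known results.

**(T5) Exponential tails** [BCS2, §§1.4–1.5]. There are a compact Pesin block $\Lambda$ and $\theta<1$ such that
$$\mu\{x:f^kx\notin\Lambda\text{ for }0\le k\le n\}\le C\theta^n.$$
On $\Lambda$, local stable and unstable leaves have uniform size, contract uniformly, and vary continuously in $C^1$. The estimate holds because homoclinic classes of $C^\infty$ surface diffeomorphisms are strongly positively recurrent.

**(T6) Local length growth** [Yo]. For each $\alpha>0$ there is $\epsilon_1>0$ with the following property. For every compact $C^\infty$ arc $\gamma$, and every Borel set $B$ of $k$-diameter at most $3\epsilon_1$,
$$\operatorname{length}f^k(\gamma\cap B)\le C_\gamma e^{\alpha k}.$$

**Lemma 7.1.** After discarding a null set of leaves, the following holds. For each $\delta>0$ there is $\epsilon>0$ such that, for every compact unstable stream arc $U$ and every closed $A\subset\Sigma$ of $n$-diameter at most $\epsilon$,
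$$\nu(U\cap A)\le C_{U,\delta}\,\lambda^{-(1-\delta)n}.$$
The same holds for stable arcs and $F^{-1}$.

*Proof.* It suffices to treat a sequence $\delta\to0$. Identify $U$ with its preimage, a compact arc of a regular leaf. We may assume that all leaf measures are carried by $H$.

*Late returns.* By (T5), there is an integer $p$ such that the sets
$$B_n=\{x:f^kx\notin\Lambda\text{ for }n\le k\le pn\}$$
satisfy $\sum\lambda^n\mu(B_n)<\infty$. Then $\sum\lambda^n1_{B_n}$ is locally integrable on almost every leaf. So we may assume $\nu(U\cap B_n)\le C\lambda^{-n}$.

Choose $\alpha$ with $3p\alpha<\delta\log\lambda$, and take $\epsilon_1$ from (T6).

*Mass on one local leaf.* Up to a null set, split $\Lambda$ into finitely many sets $\Lambda_j$ of positive measure, each in a small box in which its local leaves contain u-graphs and s-graphs. Take the boxes so small that all backward iterates of these u-graphs have length below $\epsilon_1$. Discard the leaves that give mass to the orbit of the omitted null set.

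The regular u-graphs of $\Lambda_j$ have positive transverse measure. By (4.5), its regular s-graphs therefore have finite transverse measure. By (4.4), each of these u-graphs $I$ satisfies
$$\nu(I\cap\Lambda_j)\le C.\tag{7.1}$$

*A covering bound.* By Theorem A(3) and (T4), the fibres of $\pi|_H$ have zero entropy. So for each $y\in X$ there is $n_y\ge1$ such that $H\cap\pi^{-1}(y)$ is covered by at most $e^{\alpha n_y}$ open sets of $n_y$-diameter at most $\epsilon_1$. These sets also cover $H\cap\pi^{-1}(V_y)$ for some neighbourhood $V_y$ of $y$.

Take a finite subcover of the $V_y$. Choose $\epsilon$ so that every subset of $\Sigma$ of diameter at most $\epsilon$ projects into one of its members. Let $\tilde A$ be the part of $H$ lying over $A$. Concatenate these covers up to time $n$, and use $h_{\rm top}(f|_H)=\log\lambda$ afterwards. For $k\ge n$, this covers $\tilde A$ by at most $Ce^{\alpha k}\lambda^{k-n}$ sets of $k$-diameter at most $\epsilon_1$.

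*Conclusion.* Consider the u-graphs through points of $f^k(U\cap\tilde A)\cap\Lambda_j$. They are disjoint, and their lengths are bounded below. Their $f^k$-preimages lie in a fixed extension of $U$ and have $k$-diameter at most $\epsilon_1$. By (T6) and the covering bound, there are at most $Ce^{2\alpha k}\lambda^{k-n}$ of them. Using (3.1) and (7.1),
$$\nu(U\cap A)\le C\lambda^{-n}+C\sum_{k=n}^{pn}\lambda^{-k}e^{2\alpha k}\lambda^{k-n}\le C'\lambda^{-(1-\delta)n}.\qquad∎$$

### The metric

For $x,y\in\pi(\mathcal W)$ in the same component, define
$$d(x,y)=\inf\{|\gamma|:\gamma\text{ is an su-path from }x\text{ to }y\}.$$
This is finite by (R2). By Lemma 6.1 it is a metric, and $d$-close points are uniformly close in $\Sigma$. Both $F$ and $F^{-1}$ are $\lambda$-Lipschitz for $d$. We must show that $d$ extends continuously to each component.

Fix $0<\delta<1/2$. Take $\epsilon$ from Lemma 7.1, small enough that sets of diameter $\epsilon$ lie in open discs.

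*A finite grid.* By (5.2) and Lemma 5.1, every nondegenerate continuum has points inside and outside the image of some rectangle. All nearby continua then meet the boundary of that image. By compactness in the Hausdorff metric, finitely many such boundaries meet all continua of diameter at least any prescribed positive number.

Hence there is a finite union $G$ of compact stream arcs whose complementary components, and their images under $F^{\pm1}$, have diameter at most $\epsilon$. Adding su-paths, arrange that each $G\cap\Sigma_i$ is connected and meets $FG$. Put
$$G_n=\bigcup_{|k|\le n}F^kG,\qquad G_\infty=\bigcup_nG_n .$$
Each $G_n\cap\Sigma_i$ is connected and $d$-compact, so $d$ induces its usual topology. The set $G_\infty$ is dense. Otherwise some nondegenerate unstable stream arc would have all iterates of diameter at most $\epsilon$, contradicting Lemma 7.1.

*Cells are small.* An *$n$-cell* is a component $D$ of $\Sigma\setminus G_n$. It satisfies $\operatorname{diam}F^j\overline D\le\epsilon$ for $|j|\le n+1$. For an unstable arc $U$ of $G$ and $|k|\le n+1$, Lemma 7.1 gives
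$$\nu(F^kU\cap\overline D)=\lambda^k\nu(U\cap F^{-k}\overline D)\le C\lambda^{k-(1-\delta)(n+1+k)}.$$
Sum over $k$ and $U$, and treat the stable arcs symmetrically. The total stream measure of $G_{n+1}\cap\overline D$ is at most $C\lambda^{-(1-2\delta)n}$.

The closure of $D$ lies in a disc, and the complement of $D$ in its component of $\Sigma$ is connected. So $\partial D$ is connected, by unicoherence of the sphere. Every point of $G_{n+1}\cap D$ can be joined to $\partial D$ within $G_{n+1}\cap\overline D$. Thus $G_{n+1}\cap\overline D$ is connected.

A function $d(x,\cdot)$ maps this set onto an interval and is 1-Lipschitz along each stream arc. The $d$-diameter of the set is therefore at most its total stream measure.

A point of $D\cap(G_{j+1}\setminus G_j)$, with $j\ge n$, lies in a $j$-cell contained in $D$. By the bound just proved, it is within $C\lambda^{-(1-2\delta)j}$ of $G_j\cap\overline D$. Summing over $j$,
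$$\operatorname{diam}_d(G_\infty\cap\overline D)\le r_n:=C'\lambda^{-(1-2\delta)n}.\tag{7.2}$$

*Continuity.* Join two nearby points of $G_\infty$ by a short Riemannian arc. If it misses $G_n$, their $d$-distance is at most $r_n$. Otherwise, their distance is at most $2r_n$ plus the $d$-distance between the first and last points of the arc on $G_n$. For fixed $n$, this last term tends uniformly to zero with the length of the arc.

So $d$ is uniformly continuous on $G_\infty$ and extends continuously to each component. Any two points of $\pi(\mathcal W)$ can be included in $G$, and enlarging $G$ does not change the extension. The extension therefore agrees with $d$ on $\pi(\mathcal W)$ and does not depend on $\delta$.

By Lemma 6.1, the extension is a metric. By compactness, it induces the topology. The Lipschitz bounds pass to the limit. Su-paths provide approximate midpoints, so this compact metric is geodesic.

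*Dimension.* The set $G_n$ consists of $O(n)$ arcs of total measure $O(\lambda^n)$. It is covered by $O(\lambda^{2n})$ balls of radius $\lambda^{-n}$, and it is $r_n$-dense by (7.2). So the upper box dimension is at most $2/(1-2\delta)$. Let $\delta\to0$. The Hausdorff dimension is at least the topological dimension, which is 2.

*Lengths of stream arcs.* Let $L$ be a regular unstable leaf, parametrized by $\nu_L$. Let $A_n$ be the set of points of $L\cap Z$ in the interiors of arcs of $f^{-n}\mathcal S_0$. Almost every $z\in L$ belongs to some $A_n$ and is a density point of it.

Choose a small neighbourhood of such a $z$ that is cut in two by the stable arcs through the nearby points of $A_n$. Let $z'\in L$ be close to $z$. Consider an su-path from $\pi(z)$ to $\pi(z')$ of measure at most $\nu_L([z,z'])$. By Lemmas 6.1 and 5.2, its preimage stays in this neighbourhood. It therefore meets the stable arc through every point of $A_n$ between $z$ and $z'$. The crossing inequality gives
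$$\nu_L([z,z'])\ge d(\pi z,\pi z')\ge\nu_L(A_n\cap[z,z'])=(1-o(1))\,\nu_L([z,z']).$$
So the streamline is a 1-Lipschitz curve with metric speed 1 almost everywhere. The length of each of its arcs equals its stream measure. The stable case is symmetric. ∎

## References

- **[BCH1]** P. Boyland, A. de Carvalho, T. Hall, *Unimodal measurable pseudo-Anosov maps*, arXiv:2306.16059.
- **[BCH2]** P. Boyland, A. de Carvalho, T. Hall, *The dynamics of measurable pseudo-Anosov maps*, arXiv:2306.16841.
- **[BCS1]** J. Buzzi, S. Crovisier, O. Sarig, *Measures of maximal entropy for surface diffeomorphisms*, Ann. of Math. 195 (2022).
- **[BCS2]** J. Buzzi, S. Crovisier, O. Sarig, *Strong positive recurrence and exponential mixing for diffeomorphisms*, arXiv:2501.07455.
- **[BD]** S. Ben Ovadia, J. DeWitt, *Anosov diffeomorphisms of open surfaces*, arXiv:2407.16650.
- **[BJ]** C. Bonatti, R. Langevin, with E. Jeandenans, *Difféomorphismes de Smale des surfaces*, Astérisque 250 (1998).
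- **[BLS]** E. Bedford, M. Lyubich, J. Smillie, *Polynomial diffeomorphisms of $\mathbb C^2$, IV*, Invent. Math. 112 (1993).
- **[Bu]** J. Buzzi, *$C^r$ surface diffeomorphisms with no maximal entropy measure*, Ergodic Theory Dynam. Systems 34 (2014).
- **[CGLT]** S. Crovisier, A. García-Sassi, Y. Lima, F. Tal, *Measures of maximal entropy for monotone factors of smooth surface diffeomorphisms*, arXiv:2611.07236.
- **[Da]** R. Daverman, *Decompositions of Manifolds*, Academic Press, 1986.
- **[dC]** A. de Carvalho, *Extensions, quotients and generalized pseudo-Anosov maps*, arXiv:math/0204119.
- **[dCP]** A. de Carvalho, M. Paternain, *Monotone quotients of surface diffeomorphisms*, arXiv:math/0211050.
- **[DS]** T. Downarowicz, J. Serafin, *Fiber entropy and conditional variational principles in compact non-metrizable spaces*, Fund. Math. 172 (2002).
- **[GT]** A. García-Sassi, F. Tal, *Essential factors for surface homeomorphisms*, arXiv:2610.16743.
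- **[Ha]** M. Handel, *Entropy and semi-conjugacy in dimension two*, Ergodic Theory Dynam. Systems 8 (1988).
- **[Ka]** A. Katok, *Lyapunov exponents, entropy and periodic orbits for diffeomorphisms*, Publ. Math. IHÉS 51 (1980).
- **[LS]** F. Ledrappier, J.-M. Strelcyn, *A proof of the estimation from below in Pesin's entropy formula*, Ergodic Theory Dynam. Systems 2 (1982).
- **[LY]** F. Ledrappier, L.-S. Young, *The metric entropy of diffeomorphisms, I and II*, Ann. of Math. 122 (1985).
- **[MT]** J. Milnor, W. Thurston, *On iterated maps of the interval*, Lecture Notes in Math. 1342 (1988).
- **[Yo]** Y. Yomdin, *Volume growth and entropy*, Israel J. Math. 57 (1987).
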